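\documentclass{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Cor*}{Corollary}
\newtheorem*{Que*}{Question}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\newcommand{\dmo}{\DeclareMathOperator}
\dmo{\Sep}{Sep}\dmo{\Cov}{Cov}\dmo{\CAlg}{CAlg}\dmo{\Sp}{Sp}\dmo{\Mod}{Mod}
\dmo{\Perf}{Perf}\dmo{\Fin}{Fin}\dmo{\Spec}{Spec}\dmo{\Hom}{Hom}\dmo{\Map}{Map}
\dmo{\stmod}{stmod}\dmo{\res}{res}\dmo{\tr}{tr}\dmo{\br}{br}\dmo{\Br}{Br}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\bS}{\mathbb{S}}
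\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\uR}{\underline{R}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Smith covers and separable algebras]{Smith covers and separable commutative algebras for all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite group $G$ and every connective commutative ring $G$-spectrum $R$, we classify the separable commutative algebras in compact $R$-modules. They are systems of finite \'etale covers of the geometric fixed points of $R$, glued along fixed loci in positive characteristic. For the sphere the answer is combinatorial, and all separable commutative algebras come from finite $G$-sets exactly when $G$ is solvable and all its elements have prime power order. For possibly nonconnective rings with separably closed geometric fixed points, we give a sharp criterion for the classification to agree with that of the sphere. Finally, we classify the separable commutative algebras in the stable module category of any finite group over a separably closed field. This answers a question of Balmer: the answer is yes for all $p$-groups, and no for general finite groups, at every prime.
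\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Separable commutative algebras serve as the \'etale morphisms of tensor-triangular geometry \cite{Bal11}. In an equivariant category, each finite $G$-set $Y$ provides such an algebra, namely the algebra $\unit^Y$ of functions on $Y$. These algebras are called \emph{standard}, and the basic problem is to find all the others. It was raised for modular representations in \cite[Question 4.7]{Bal15}.

\begin{Que*}[Balmer]
Over a separably closed field $k$ of characteristic $p$, is every separable commutative algebra in $\stmod(kG)$ standard?
\end{Que*}

Balmer and Carlson \cite{BC} proved this for cyclic $p$-groups, and Naumann and Pol \cite{NP} treated groups of $p$-rank one. In higher rank, Mathew \cite{Mat} determined those separable algebras which are finite covers in the sense of Galois theory.

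Naumann, Pol and Ramzi \cite{NPR} studied the corresponding problem for a commutative algebra $R$ in genuine $G$-spectra. Write $\Sep(R)$ for the category of separable commutative algebras in compact $R$-modules. Their main theorem says that every object of $\Sep(R)$ is standard if, for all $K\le G$:
\begin{enumerate}
\item $(\Phi^KR)^{hU}$ and $(\Phi^KR)^{tU}$ are indecomposable for all $1\ne U\le W_G(K)$;
\item a retraction condition holds in the associated Tate categories;
\item $\Phi^KR$ is separably closed.
\end{enumerate}
Under a fourth condition on $\pi_0$ they also identify the morphisms. Condition (1) forces $G$ to be a $p$-group (Remark~\ref{rem:compare}). Outside $p$-groups, they compute $\Sep(\bS_G)$ for cyclic groups of order $pq$. In a sequel \cite{NPRGal} they determine the finite covers of $\bS_G$ for every $G$, and leave the classification of all separable algebras open.

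Our main result gives this classification for all finite groups, and for all connective rings. Put $S_H=\Spec\pi_0\Phi^HR$. If $K\lhd H$ and $H/K$ is a nontrivial $p$-group, let $S_K^{[H]}$ be the fixed locus of $H/K$ in $S_K\otimes\F_p$. Restriction from $H$ to $K$ defines a map $S_K^{[H]}\to S_H$. We call this structure the \emph{Smith scheme} $S(R)$. A \emph{cover} of it is an equivariant family of finite \'etale maps $X_H\to S_H$ with transitive identifications
\[
X_K^{[H]}\cong X_H\times_{S_H}S_K^{[H]};
\]
see Definition~\ref{def:smith}.

\begin{Thm*}[\ref{thm:main}]
For every finite group $G$ and every connective $R\in\CAlg(\Sp_G)$, geometric fixed points induce an equivalence
\[
\Sep(R)\op\xrightarrow{\ \sim\ }\Cov(S(R)).
\]
\end{Thm*}

Let $O^p(H)$ denote the smallest normal subgroup of $H$ of $p$-power index.

\begin{Cor*}[\ref{cor:sphere}, \ref{cor:standard}]
A separable commutative algebra in compact $G$-spectra, or in compact derived Mackey functors, is the same as a conjugation-equivariant family of finite $W_G(H)$-sets $X_H$ and bijections $(X_{O^p(H)})^H\cong X_H$, one for each $H$ and $p$ with $O^p(H)\neq H$. No relations are imposed on these bijections. All such algebras are standard if and only if $G$ is solvable and each of its elements has prime power order.
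\end{Cor*}

The theorem of \cite{NPR} does not assume connectivity. The next result contains it. It allows any finite group, and shows that condition (2), the fourth condition and the homotopy fixed point half of (1) are unnecessary.

\begin{Thm*}[\ref{thm:nonconn}]
Suppose that all $\Phi^KR$ are separably closed. If $(\Phi^KR)^{tP}$ is indecomposable for all $K$ and all nontrivial $P\le W_G(K)$ of prime power order, then $\Sep(\bS_G)\simeq\Sep(R)$. This condition is also necessary if one requires the same conclusion after localizing away from every family of subgroups.
\end{Thm*}

Stable module categories are covered by neither theorem, but their separable algebras admit a description of the same kind.

\begin{Thm*}[\ref{thm:stmod}, \ref{ex:counter}]
Let $k$ be separably closed of characteristic $p$. For any finite group $G$, the category $\Sep(\stmod(kG))\op$ is equivalent to the category of presheaves of finite sets $X$ on the orbit category of nontrivial $p$-subgroups such that $X(Q)\cong X(K)^Q$ for $1\ne K\lhd Q$. Balmer's question has a positive answer for all $p$-groups. For each $p$ it has a negative answer for some solvable group of $p$-rank two.
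\end{Thm*}

We make no claim about other nonconnective rings.

Like \cite{NPR}, we remove one conjugacy class of subgroups at a time. For connective rings we replace the Tate categories of \cite{NPR} by a connective gluing square, which reduces the problem to commutative algebra. The description of idempotents that we use extends that of Dress \cite{Dre} for the Burnside ring, in the spirit of Th\'evenaz's work on Brauer quotients \cite{The}. For stable module categories, the key point is that a separable algebra carries Steenrod operations, by Ramzi's lifting theorem \cite{Ram}. An argument of Serre \cite{Ser} then constrains its support, and Balmer's splitting tower \cite{Bal14} reduces the problem to Mathew's theorem.

\subsection*{Notations}
\begin{enumerate}
\item $G$ is a finite group, $W_G(K)=N_G(K)/K$, and $\Fin_G$ is the category of finite $G$-sets.
\item $\Sep(\cC)$ is the category of separable commutative algebras in $\cC$, and $\Sep(R)=\Sep(\Mod_{\Sp_G}(R)^\omega)$. We write $\Hom(A,A')$ for the set of algebra maps.
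\item For a family of subgroups $\cF$ we put $M/\cF=M\otimes\wt E\cF$.
\item If a finite group $W$ acts on an $\mathbb E_\infty$-ring $B$, then $\Perf(B)^{tW}$ is the idempotent completion of the Verdier quotient of $\Perf(B)^{hW}$ by the thick ideal generated by the algebra $B^{W/1}$. There the algebra $B^{W/Q}$ has $\pi_0=\pi_0B^{tQ}$; see \cite[Section 4]{NPR}.
\item $B$ is \emph{separably closed} if $\Fin\op\to\Sep(\Perf(B))$ is an equivalence.
\item Geometric points take values in algebraically closed fields $\Omega$.
\end{enumerate}

\section{Preliminaries}

We begin with some general tools. Let $\cC$ be an idempotent complete, symmetric monoidal stable $\infty$-category in which all objects are dualizable.

\begin{Thm}[{\cite[Theorem B and Corollary 3.24]{Ram}}]\label{thm:ramzi}
$\Sep(\cC)$ is equivalent to the ordinary category of separable commutative algebras in the homotopy category of $\cC$. The space of maps from a separable algebra to any commutative algebra is discrete. The functor $\Sep$ preserves limits.
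\end{Thm}

A commutative algebra $D$ is \emph{descendable} if it generates $\cC$ as a thick tensor ideal. In that case every $A'$ is the totalization of $A'\otimes D^{\otimes\bullet+1}$ \cite[Section 3]{Mat}, so for separable $A$ we have
\begin{equation}\label{eq:descent}
\Hom(A,A')=\mathrm{eq}\big(\Hom(A,A'\otimes D)\rightrightarrows\Hom(A,A'\otimes D\otimes D)\big).
\end{equation}

\begin{Lem}\label{lem:graph}
Let $A,B\in\Sep(\cC)$, and let $\delta\in\pi_0(A\otimes A)$ be the idempotent with $(A\otimes A)[\delta^{-1}]=A$.
\begin{itemize}
\item[(a)] Maps $f\colon A\to B$ correspond, via $f\mapsto(1\otimes f)\delta$, to idempotents $e$ of $A\otimes B$ for which $B\to(A\otimes B)[e^{-1}]$ is an equivalence.
\item[(b)] Two maps $f,g\colon A\to B$ agree if and only if $(f,g)(\delta)=1$.
\item[(c)] If the multiplication $B\otimes_AB\to B$ is an equivalence, then $f$ is the projection onto a direct factor.
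\end{itemize}
\end{Lem}

\begin{proof}
The inverse in (a) sends $e$ to $A\to(A\otimes B)[e^{-1}]\simeq B$. In (b), both conditions say that $(f,g)\colon A\otimes A\to B$ factors through the multiplication of $A$. For (c), the $A$-module $B$ is a retract of $A\otimes B$, so it has a dual $B^\vee$. The fibre $I$ of $f$ satisfies $B\otimes_AI=0$. As $B^\vee$ is a $B$-module, also $B^\vee\otimes_AI=0$. Hence $B\to\Sigma I$ is null and $f$ splits $A$-linearly.
\end{proof}

The next lemma is essentially \cite[Proposition 10.5]{NP}; the proof shows that no finiteness of the degree is needed.

\begin{Lem}\label{lem:etale}
Let $B$ be a connective $\mathbb E_\infty$-ring and $A\in\Sep(\Perf(B))$. Then $A$ is a finitely generated projective $B$-module and $\pi_0A$ is finite \'etale over $\pi_0B$.
\end{Lem}

\begin{proof}
For a geometric point $B\to\Omega$, the ring $\pi_*(A\otimes_B\Omega)$ is finite dimensional, graded commutative and separable over $\Omega$. All its graded modules are projective, so it has no nonzero nilpotent homogeneous ideal. It is therefore reduced and concentrated in degree $0$. A perfect module whose geometric fibres lie in degree $0$ is finitely generated projective, and a finite projective algebra with reduced geometric fibres is \'etale.
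\end{proof}

We will glue algebras by the following form of Beauville--Laszlo patching.

\begin{Lem}\label{lem:excision}
Let $R\to\wt R$ be a map in $\CAlg(\Sp_G)$ which restricts to an equivalence on all subgroups in a family $\cF$. Then
\[
\Sep(R)\simeq\Sep(R/\cF)\times_{\Sep(\wt R/\cF)}\Sep(\wt R).
\]
\end{Lem}

\begin{proof}
The functor $\Mod(R)\to\Mod(R/\cF)\times_{\Mod(\wt R/\cF)}\Mod(\wt R)$ has the right adjoint $(M',\wt M)\mapsto M'\times_{\wt M/\cF}\wt M$. The unit is an equivalence, because $E\cF_+\otimes R\simeq E\cF_+\otimes\wt R$. Suppose that $M'\times_{\wt M/\cF}\wt M=0$. Tensoring with $E\cF_+$ shows $\wt M=\wt M/\cF$. Hence $M'=0$, and then $\wt M\simeq M'\otimes_R\wt R=0$. So the right adjoint is conservative and the functor is an equivalence. Now pass to dualizable objects, which are the compact ones, and apply Theorem~\ref{thm:ramzi}.
\end{proof}

The last lemma of this section is \cite[Theorem 6.3]{NPR} without the retraction condition.

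\begin{Lem}\label{lem:tate}
Let a $p$-group $P$ act on an $\mathbb E_\infty$-ring $B$, with $B^{tQ}$ indecomposable for all $1\ne Q\le P$. If $Y,Z\in\Fin_P$ have no free orbits, then $\Map_P(Z,Y)\to\Hom(B^Y,B^Z)$ is bijective in $\Perf(B)^{tP}$. Free orbits give the zero algebra.
\end{Lem}

\begin{proof}
We may assume $Z=P/U$. The idempotents of $B^{Y\times Z}$ correspond to unions of non-free orbits. By Lemma~\ref{lem:graph}(a), algebra maps correspond to such unions $\Gamma$ for which $B^Z\to B^\Gamma$ is an equivalence. Then $\Gamma$ is a single orbit $P/V$ with $1\ne V\le U$. If $V\ne U$, then $N_U(V)\ne V$, so $\Gamma\times_Z\Gamma$ has a non-free orbit off the diagonal. This contradicts $B^\Gamma\otimes_{B^Z}B^\Gamma\simeq B^\Gamma$. So $\Gamma$ is the graph of a map $Z\to Y$.
\end{proof}

\section{Smith schemes}

In this section we define the target of our classification and use it to describe the idempotents of a Green functor. All Green functors are commutative.

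A \emph{$p$-step} is a pair $K\lhd H$ of subgroups of $G$ such that $H/K$ is a nontrivial $p$-group. A \emph{step} is a $p$-step for some prime $p$. If $H/K$ acts on $T=\Spec B$, we put
\[
T^{[H]}=\Spec B/(p,\ hb-b : h\in H,\ b\in B).
\]
Thus $T^{[H]}(\Omega)=T(\Omega)^H$ if $\Omega$ has characteristic $p$, and $T^{[H]}(\Omega)$ is empty otherwise.

\begin{Def}\label{def:smith}
A \emph{Smith scheme} $S$ consists of:
\begin{itemize}
\item[(a)] affine schemes $S_H$ for $H\le G$, with a $G$-action on $\coprod_HS_H$ such that $gS_H=S_{gHg^{-1}}$ and $H$ acts trivially on $S_H$;
\item[(b)] maps $\rho_{K,H}\colon S_K^{[H]}\to S_H$ for all steps, compatible with the $G$-action, such that $\rho_{K,H}=\rho_{L,H}\rho_{K,L}$ on $S_K^{[H]}$ whenever $K<L<H$ with $L\lhd H$.
\end{itemize}
Morphisms are equivariant families of maps commuting with the $\rho_{K,H}$. A morphism $X\to S$ is a \emph{cover} if each $X_H\to S_H$ is finite \'etale and, for each step, the map
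\begin{equation}\label{eq:cover}
X_K^{[H]}\longrightarrow X_H\times_{S_H}S_K^{[H]}
\end{equation}
is an isomorphism. We write $\Cov(S)$ for the category of covers of $S$.
\end{Def}

\begin{Rem}\label{rem:points}
If the $X_H\to S_H$ are finite \'etale, then $X_K^{[H]}$ is open and closed in $X_K\times_{S_K}S_K^{[H]}$, so both sides of \eqref{eq:cover} are finite \'etale over $S_K^{[H]}$. Hence the cover condition says that, for each geometric point $s$ of $S_K^{[H]}$, the $H$-fixed points in the fibre over $s$ map bijectively to the fibre over $\rho(s)$. Likewise, whether a family of maps between two covers commutes with $\rho$ can be checked on geometric points. Covers pull back along morphisms of Smith schemes.
\end{Rem}

\begin{Cons}\label{cons:S}
For a Mackey functor $\underline M$, let $\br_H\colon\underline M(H)\to M_H$ be the quotient by the transfers from proper subgroups. For $K\lhd H$ and $L\le H$, the double coset formula gives
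\begin{equation}\label{eq:mackey}
\br_K\res^H_K\tr_L^Hm=
\begin{cases}\sum_{h\in H/L}h\,\br_K\res^L_Km&\text{if }K\le L,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
For a Green functor $\uR$ put $S_H=\Spec R_H$. For a $p$-step, \eqref{eq:mackey} shows that $\br_K\res^H_K$ induces a ring map $R_H\to R_K/(p,hb-b)$. These maps define a Smith scheme $S(\uR)$.

For connective $R\in\CAlg(\Sp_G)$ we set $S(R)=S(\underline\pi_0R)$. If $M$ is a connective $G$-spectrum, then $M_H=\pi_0\Phi^HM$ by isotropy separation. Therefore $S(-)$ takes relative tensor products of connective rings to fibre products. Moreover $S(R/\cF)$ is obtained from $S(R)$ by making $S_H$ empty for $H\in\cF$.
\end{Cons}

If a finite group $W$ acts on a ring $B$, then $B$ is integral over $B^W$, and the geometric points of $B^W$ are the $W$-orbits of geometric points of $B$ \cite[V, \S\S1--2]{Bou}. We write $\Br_W(B)=B^W/\sum_{Q<W}\tr_Q^WB^Q$, and use the same notation for modules.

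\begin{Lem}\label{lem:invariants}
Let a finite group $W$ act on a ring $B$.
\begin{itemize}
\item[(a)] If $s\colon B\to\Omega$ vanishes on $\tr_1^WB$, then the characteristic of $\Omega$ is a prime dividing the order of the stabilizer of $s$.
\item[(b)] Let $W\ne1$. Then $\Br_W(B)=0$ unless $W$ is a $p$-group. In that case $(\Spec B)^{[W]}\to\Spec\Br_W(B)$ is integral and bijective on geometric points.
\end{itemize}
\end{Lem}

\begin{proof}
Let $I$ be the stabilizer of a geometric point $s$. Let $Q$ be a Sylow subgroup of $I$ for the characteristic of $\Omega$, with $Q=1$ in characteristic zero. The map $s\circ\tr_Q^W$ is the sum of the ring homomorphisms $s\circ g\colon B^Q\to\Omega$ over $gQ\in W/Q$. Exactly $[I:Q]$ of these equal $s|_{B^Q}$, and $[I:Q]$ is invertible in $\Omega$. By linear independence of characters, $s\circ\tr_Q^W\ne0$. This proves (a). It also shows that if $s$ kills all proper transfers, then $Q=I=W$. Conversely, a fixed point of a $p$-group in characteristic $p$ kills all proper transfers. This proves (b).
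\end{proof}

\begin{Not}\label{not:minimal}
Given a nonzero Green functor $\uR$, choose $K$ minimal with $R_K\ne0$, and put $W=W_G(K)$. Then $\uR(L)=0$ for all $L<K$, and $B:=\uR(K)$ equals $R_K$.
\end{Not}

\begin{Prop}\label{prop:idem}
The idempotents of $\uR(G)$ correspond bijectively, via $e\mapsto(\br_H\res^G_He)_H$, to the $G$-invariant families of idempotents $e_H\in R_H$ such that $\rho_{L,H}^*e_H$ is the restriction of $e_L$ for every step $L\lhd H$.
\end{Prop}

\begin{proof}
We induct on the number of $H$ with $R_H\ne0$; if there are none, then $\uR=0$. Use Notation~\ref{not:minimal}, and let $\uR'$ be the quotient of $\uR$ by the transfers from conjugates of $K$. Then $R'_H=0$ if $H$ is conjugate to $K$, and $R'_H=R_H$ otherwise.

Put $I=\tr_K^GB$. Since $\res^G_K\tr_K^G=\tr_1^W$, restriction maps $I$ onto $\tr_1^WB$. Its kernel $J$ satisfies $JI=0$ by Frobenius reciprocity. Hence $J^2=0$ and
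\[
\uR(G)/J\cong\uR'(G)\times_{B^W/\tr_1^WB}B^W .
\]
So an idempotent of $\uR(G)$ is the same as a pair of idempotents in $\uR'(G)$ and $B^W$ which agree in $B^W/\tr_1^WB$. By induction this gives injectivity.

Given a family $(e_H)$, induction provides the corresponding $e'\in\uR'(G)$. We must check that $e'$ and $e_K$ agree at each geometric point of $B^W/\tr_1^WB$. By Lemma~\ref{lem:invariants}(a), such a point is the image of a point $s$ of $S_K^{[H]}$ for some step $K\lhd H$. The value of $e'$ there is $e_H(\rho(s))=e_K(s)$.
\end{proof}

\section{The classification for connective rings}

Throughout this section $R\in\CAlg(\Sp_G)$ is connective. Let $\cP(R)$ be the full subcategory of the homotopy category of $R$-modules on the retracts of the modules $R^Y\simeq R\otimes Y_+$, for $Y\in\Fin_G$. We start with a familiar argument from the theory of weight structures.

\begin{Lem}\label{lem:heart}
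Every $A\in\Sep(R)$ lies in $\cP(R)$. Base change $\Sep(R)\to\Sep(\tau_{\le0}R)$ is an equivalence.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:etale}, the geometric fixed points of $A$ and of its dual $A^\vee$ are connective. By isotropy separation, so are $A$ and $A^\vee$. Choose a map $F\to A$ which is surjective on $\underline\pi_0$, where $F$ is a sum of modules $R^Y$. Its fibre $N$ is connective, so $[A,\Sigma N]=\pi_{-1}^G(A^\vee\otimes_RN)=0$. Thus $A$ is a retract of $F$, and by compactness of a finite subsum.

Since $[R^Y,R^Z]=\underline\pi_0R(Y\times Z)$, the symmetric monoidal functor $\cP(R)\to\cP(\tau_{\le0}R)$ is an equivalence. Now apply Theorem~\ref{thm:ramzi}.
\end{proof}

\begin{Prop}\label{prop:ff}
For $A\in\Sep(R)$, the map $S(A)\to S(R)$ is a cover. The resulting functor $\Sep(R)\op\to\Cov(S(R))$ is fully faithful and commutes with base change along maps of connective rings.
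\end{Prop}

\begin{proof}
Each $A_H$ is finite \'etale over $R_H$ by Lemma~\ref{lem:etale}. Let $K\lhd H$ be a step and $s$ a geometric point of $S_K^{[H]}$. By \eqref{eq:mackey}, restriction induces a map
\[
M_H\otimes_{\rho(s)}\Omega\longrightarrow\Br_{H/K}(M_K\otimes_s\Omega),
\]
natural in $M\in\cP(R)$. For a finite $H/K$-set $F$ we have $\Br_{H/K}(\Omega^F)=\Omega^{F^H}$. For $M=R^Y$ the displayed map is therefore the identity of $\Omega^{Y^H}$. So it is an isomorphism for all $M\in\cP(R)$. For $M=A$, with $F$ the fibre of $S(A)_K$ over $s$, this is the condition of Remark~\ref{rem:points}. Compatibility with base change follows from Construction~\ref{cons:S}.

By Lemma~\ref{lem:graph}(a), maps $A\to A'$ correspond to idempotents $e$ of $A\otimes_RA'$ for which $A'\to(A\otimes_RA')[e^{-1}]$ is an equivalence. This condition can be tested on geometric fixed points. These are projective, so it can be tested on each $\pi_0\Phi^H$. By Proposition~\ref{prop:idem} for $A\otimes_RA'$, such idempotents correspond to $G$-invariant families of open and closed subschemes
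\[
\Gamma_H\subseteq S(A)_H\times_{S_H}S(A')_H
\]
which map isomorphically to $S(A')_H$ and satisfy $\rho^{-1}\Gamma_H=\Gamma_K^{[H]}$ for all steps. Since $\rho$ is injective on fibres, these are exactly the graphs of the morphisms of covers $S(A')\to S(A)$.
\end{proof}

For essential surjectivity we need to recognize some permutation modules.

\begin{Lem}\label{lem:perm}
Let a finite group $W$ act compatibly on a ring $B$ and on a finite \'etale $B$-algebra $E$. As a $B$-module with semilinear $W$-action, $E$ is a retract of $B^Y$ for some $Y\in\Fin_W$.
\end{Lem}

\begin{proof}
Let $N=\bigoplus_{U\le W}B^{W/U}$. The claim is that $\mathrm{id}_E$ lies in the image of the composition map
\[
\Hom_B(N,E)^W\otimes_{B^W}\Hom_B(E,N)^W\longrightarrow\Hom_B(E,E)^W .
\]
This map commutes with flat base change on $B^W$, so we may assume that $B^W$ is strictly henselian. The ring $B$ is integral over $B^W$, and its maximal ideals form one $W$-orbit. Hence $B$ is a finite product of strictly henselian rings, permuted transitively. Let $B_0$ be one factor and $I$ its stabilizer. Then $E\otimes_BB_0=B_0^{Y_0}$ for a finite $I$-set $Y_0$, and $E$ is coinduced from this $I$-equivariant module. As $B_0^{Y_0}$ is a retract of $B^{Y_0}$, the module $E$ is a retract of $B^{W\times_IY_0}$.
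\end{proof}

Let $\uR$, $K$, $W$ and $B$ be as in Notation~\ref{not:minimal}. Let $\wt R$ be the Eilenberg--MacLane ring of the Green functor
\[
Y\longmapsto\Map_W(Y^K,B),
\]
whose transfers are sums over fibres. Put $\wt S=S(\wt R)$.

\begin{Prop}\label{prop:fixedpoint}
Every cover $X$ of $\wt S$ is isomorphic to $S(A)$ for some $A\in\Sep(\wt R)$.
\end{Prop}

\begin{proof}
The functor $M\mapsto M_K$, from $\cP(\wt R)$ to $B$-modules with semilinear $W$-action, is symmetric monoidal and sends $\wt R^Y$ to $B^{Y^K}$. It is fully faithful, because $[\wt R^Y,\wt R^Z]=\Map_W(Y^K\times Z^K,B)$. Every finite $W$-set embeds in some $Y^K$. So by Lemma~\ref{lem:perm} the essential image contains the coordinate ring of $X_K$. Transporting its algebra structure and applying Theorem~\ref{thm:ramzi}, we get $A\in\Sep(\wt R)$ and a $W$-equivariant isomorphism $\phi_K\colon S(A)_K\cong X_K$. We extend it equivariantly to the conjugates $K'$ of $K$, and show that it extends to an isomorphism of covers.

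Write $B_{K'}=\uR(K')$. The value of the Green functor at $H$ is $(\prod_{K'\le H}B_{K'})^H$. The factor belonging to a non-normal $K'$ is transferred from $N_H(K')$, so
\[
\wt R_H=\prod_{K'\trianglelefteq H}\Br_{H/K'}(B_{K'}).
\]
Let $H$ not be conjugate to $K$. By Lemma~\ref{lem:invariants}(b), the map
\begin{equation}\label{eq:homeo}
\rho\colon\coprod_{\text{steps }K'\lhd H}\wt S_{K'}^{[H]}\longrightarrow\wt S_H
\end{equation}
is integral and bijective on geometric points, hence a universal homeomorphism. Pullback along it is an equivalence on finite \'etale schemes \cite[Tag 04DZ]{Stacks}. By \eqref{eq:cover}, there is therefore a unique isomorphism $\phi_H\colon S(A)_H\cong X_H$ compatible with the $\phi_{K'}$ and $\rho_{K',H}$. By uniqueness the family $\phi$ is equivariant.

It remains to check compatibility with $\rho_{L,H}$ for a $p$-step with $L$ not conjugate to $K$. Let $x$ be a geometric point of $S(A)_L^{[H]}$, necessarily of characteristic $p$. By \eqref{eq:homeo} for $L$ and by \eqref{eq:cover}, we have $x=\rho_{K',L}(x')$ for a unique pair $(K',x')$, and $L/K'$ is a $p$-group. By uniqueness, $H$ normalizes $K'$ and fixes $x'$. Transitivity gives
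\[
\phi\,\rho_{L,H}(x)=\phi\,\rho_{K',H}(x')=\rho_{K',H}\,\phi(x')=\rho_{L,H}\,\phi(x).\qedhere
\]
\end{proof}

\begin{Thm}\label{thm:main}
Let $G$ be a finite group and let $R\in\CAlg(\Sp_G)$ be connective. Then $A\mapsto S(A)$ is an equivalence $\Sep(R)\op\simeq\Cov(S(R))$.
\end{Thm}

\begin{proof}
By Proposition~\ref{prop:ff} it remains to realize a given cover $X$. We induct on the number of $H$ with $R_H\ne0$, the case $R=0$ being trivial. By Lemma~\ref{lem:heart} we may assume that $R$ is the Eilenberg--MacLane ring of a Green functor $\uR$. Take $K$ and $\wt R$ as above, and let $\cF$ be the family generated by $K$.

Pullback along the elements of $Y^K=\Map_G(G/K,Y)$ defines ring maps $\uR(Y)\to\Map_W(Y^K,B)$. They commute with transfers, because $\uR$ vanishes on the proper subgroups of $K$. We obtain a map $R\to\wt R$ which is an equivalence on all subgroups in $\cF$.

By induction, the pullback of $X$ to $S(R/\cF)$ is realized by some $A'\in\Sep(R/\cF)$. By Proposition~\ref{prop:fixedpoint}, its pullback to $\wt S$ is realized by some $\wt A\in\Sep(\wt R)$. The base changes of $A'$ and $\wt A$ to the connective ring $\wt R/\cF$ realize the same cover. Proposition~\ref{prop:ff} gives a unique equivalence between them inducing this identification, and Lemma~\ref{lem:excision} glues them to $A\in\Sep(R)$.

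We now have isomorphisms $\alpha$ and $\beta$ between the pullbacks of $S(A)$ and $X$ to $S(R/\cF)$ and to $\wt S$, respectively, which agree over $S(\wt R/\cF)$. Define $\phi_H\colon S(A)_H\cong X_H$ to be $\alpha_H$ for $H\notin\cF$, and $\beta_H$ for $H$ conjugate to $K$; the remaining levels are empty. Then $\phi$ pulls back to $\beta$. It commutes with $\rho_{L,H}$ for $L\notin\cF$ because $\alpha$ does. It commutes with $\rho_{K',H}$ because $\beta$ does and $\wt S_{K'}^{[H]}=S(R)_{K'}^{[H]}$. Hence $S(A)\cong X$.
\end{proof}

\section{The sphere and other examples}

We now spell out Theorem~\ref{thm:main} in the cases considered in \cite{NPR}. Let $\Z_G$ be the inflation of $\Z$, whose modules are the derived Mackey functors.

\begin{Def}
A \emph{Smith $G$-set} consists of finite sets $X_H$ with a $G$-action as in Definition~\ref{def:smith}(a), and a $G$-equivariant family of bijections
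\[
\sigma_{H,p}\colon(X_{O^p(H)})^H\xrightarrow{\ \sim\ }X_H
\]
indexed by the pairs $(H,p)$ with $O^p(H)\ne H$. Morphisms are equivariant families of maps commuting with the $\sigma_{H,p}$.
\end{Def}

\begin{Cor}\label{cor:sphere}
For $R=\bS_G$ and $R=\Z_G$, the category $\Sep(R)\op$ is equivalent to the category of Smith $G$-sets. The algebra $R^Y$ corresponds to $(Y^H)_H$.
\end{Cor}

\begin{proof}
Here $S_H=\Spec\Z$ with trivial action, and $S_K^{[H]}=\Spec\F_p$ for a $p$-step. By Minkowski's theorem, a cover consists of finite sets $X_H$ with transitive equivariant bijections $\rho_{K,H}\colon X_K^H\cong X_H$. For a $p$-step we have $O^p(K)=O^p(H)$. Put $\sigma_{H,p}=\rho_{O^p(H),H}$, read as the identity if $O^p(H)=H$. Transitivity forces $\rho_{K,H}=\sigma_{H,p}\sigma_{K,p}^{-1}$. Conversely, this formula is transitive for any choice of the $\sigma_{H,p}$.
\end{proof}

For $G=C_{pq}$, a Smith $G$-set amounts to a $G$-set $X_1$ together with a permutation of $X_1^G$, namely the discrepancy between $\sigma_{G,p}$ and $\sigma_{G,q}$. This recovers \cite[Theorem 10.8]{NPR}.

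\begin{Cor}\label{cor:standard}
Let $R=\bS_G$ or $R=\Z_G$. The following are equivalent:
\begin{itemize}
\item[(a)] $\Fin_G\op\to\Sep(R)$ is an equivalence;
\item[(b)] every object of $\Sep(R)$ is standard;
\item[(c)] $G$ is solvable and each of its elements has prime power order.
\end{itemize}
\end{Cor}

\begin{proof}
Assume (c). The abelianization of each subgroup $H\ne1$ is then a nontrivial group of prime power order. So $O^p(H)\ne H$ for exactly one $p$. By induction on $|H|$, every Smith $G$-set has a unique isomorphism to $(X_1^H)_H$ which is the identity on $X_1$. This gives (a), and (a) implies (b).

Suppose that (c) fails. If $G$ is not solvable, let $X_H$ be a point for solvable $H$ and empty otherwise. This Smith $G$-set is not standard, since $X_1$ is a point and $X_G$ is empty. Otherwise $G$ has a cyclic subgroup $C$ of order $pq$ with $p\ne q$. Let all $X_H$ be $\{0,1\}$, with $G$ acting through the index $H$ only. Let $\sigma_{H,q}$ be the transposition for $H$ conjugate to $C$, and let all other bijections be identities. The two composite bijections $X_1^C\to X_C$ differ, whereas they agree for a standard object.
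\end{proof}

Thus all separable commutative algebras are standard for $S_3$, $A_4$ and $S_4$, for instance.

\begin{Exa}
For the $p$-local sphere, $S_H=\Spec\Z_{(p)}$ and only $p$-steps contribute. A separable commutative algebra is thus an equivariant family of finite \'etale $\Z_{(p)}$-schemes $X_H$, with equivariant isomorphisms $(X_{O^p(H)}\otimes\F_p)^H\cong X_H\otimes\F_p$ for $O^p(H)\ne H$. This case was left open in \cite[Remark 10.12]{NPR}.
\end{Exa}

\begin{Exa}
Let $R$ represent the constant Green functor of a separably closed field $k$ of characteristic $p$. Then $S_H$ is $\Spec k$ for $p$-subgroups and is empty otherwise. A cover is determined by the $G$-set $X_1$, so $\Sep(R)\simeq\Fin_G\op$ for every finite group $G$. Wisdom \cite{Wis} proved a related result for Tambara functors.
\end{Exa}

\section{Separably closed geometric fixed points}

In this section $R$ need not be connective, and we compare it with the sphere.

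\begin{Thm}\label{thm:nonconn}
Let $R\in\CAlg(\Sp_G)$ and let $\cF_0$ be a possibly empty family. Suppose that $\Phi^KR$ is separably closed for all $K\notin\cF_0$. The following are equivalent:
\begin{itemize}
\item[(a)] $(\Phi^KR)^{t(H/K)}$ is indecomposable for every step $K\lhd H$ with $K\notin\cF_0$;
\item[(b)] $\Sep(\bS_G/\cF)\to\Sep(R/\cF)$ is an equivalence for every family $\cF\supseteq\cF_0$.
\end{itemize}
\end{Thm}

\begin{proof}
Let $\cF\supseteq\cF_0$, let $K$ be minimal outside $\cF$, and let $\cF'$ be obtained by adding the conjugates of $K$. Put $W=W_G(K)$ and $B=\Phi^KR$. By \cite[Theorem 8.2 and Lemma 7.6]{NPR} and Theorem~\ref{thm:ramzi}, we have
\begin{equation}\label{eq:fracture}
\Sep(R/\cF)\simeq\Sep(R/\cF')\times_{\Sep(\Perf(B)^{tW})}\Fin_W\op ,
\end{equation}
where the first leg $\overline\Phi^K$ is induced by $\Phi^K$. The same holds for $\bS_G$, compatibly with base change. We will use that $\bS^{tP}$ is indecomposable for nontrivial groups $P$ of prime power order \cite[Theorem 5.5]{NPR}.

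Assume (a). Call an object of $\Sep(\Perf(\bS)^{tW})$ \emph{locally standard} if it is standard on each subgroup of prime power order. By descending induction on $\cF$, it suffices to prove two things: that both legs of \eqref{eq:fracture} for the sphere take locally standard values, and that base change to $B$ is fully faithful on locally standard objects.

The first claim is clear for the leg $\Fin_W\op$. For the other leg, let $K\lhd H$ be a $p$-step. Let $\mathscr G$ be the family of subgroups of $H$ which do not properly contain $K$. It contains every subgroup of $H$ lying in $\cF'$, and $(H/L)^K$ is a free $H/K$-set for $L\in\mathscr G$. So the restriction of $\overline\Phi^K$ to $H/K$ factors through $\Sep(\bS_H/\mathscr G)$. The Weyl groups in $H$ of subgroups outside $\mathscr G$ are $p$-groups, so all objects of $\Sep(\bS_H/\mathscr G)$ are standard by \cite[Corollary 9.8]{NPR}. This proves the first claim.

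For the second, we may assume $W\ne1$. Let $Y=\coprod_pW/W_p$, where the $W_p$ are Sylow subgroups for the primes dividing $|W|$. Their indices have greatest common divisor $1$. So a suitable combination of transfers splits the unit of $\bS^Y$ in $\Perf(\bS)^{hW}$, and $\bS^Y$ is descendable in the Tate category. All isotropy groups of $Y$ and $Y\times Y$ have prime power order. By \eqref{eq:descent} and the coinduction adjunction, it suffices to compare sets of maps in the Tate categories of such subgroups. There the algebras are standard, and Lemma~\ref{lem:tate} applies to both $\bS$ and $B$.

Now assume (b), and let $P=H/K$ for a step with $K\notin\cF_0$. Choose $\cF$ as above. Compare the fibres of the projections from \eqref{eq:fracture} to $\Sep(-/\cF')\times\Fin_W\op$ on maximal subgroupoids. We find that base change is bijective on isomorphisms $\overline\Phi^KA'\simeq\bS^Z$, for all $A'\in\Sep(\bS_G/\cF')$ and $Z\in\Fin_W$. Taking $A'=0$ and $Z=W/P$ shows that $B^{tP}\ne0$.

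Next let $A'$ be the standard algebra of $G/H\amalg G/H$, and let $Z$ be the $K$-fixed points of this $G$-set. Then $Z$ contains two copies of $W/P$, with idempotents $\epsilon_1$ and $\epsilon_2$. An idempotent $e\in\pi_0B^{tP}$ defines an automorphism $\theta$ of $B^Z$ which exchanges the two copies of $B^{W/P}[e^{-1}]$ and is the identity elsewhere. Since $\theta$ comes from the sphere, so does $e=\theta(\epsilon_1)\epsilon_2$, as an idempotent of $\pi_0\bS^{tP}$. Hence $e\in\{0,1\}$.
\end{proof}

\begin{Rem}\label{rem:compare}
Condition (1) of the introduction for $K=1$ forces $G$ to be a $p$-group. Indeed, the idempotents of $\pi_0\bS^{tG}$ are those of $\Z/|G|$, by the proof of \cite[Theorem 5.5]{NPR}. The $p$-primary one restricts to $1$ on subgroups of order $p$, and to $0$ on subgroups of prime order $q\ne p$. So if $B^{tC_p}$ and $B^{tC_q}$ are both nonzero, then $B^{tG}$ is decomposable.

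On the other hand, Theorem~\ref{thm:nonconn} and Corollary~\ref{cor:standard} give $\Fin_G\op\simeq\Sep(R)$ from conditions (3) and (a) alone, for every solvable group whose elements have prime power order.
\end{Rem}

\section{Stable module categories}

Let $k$ be a separably closed field of characteristic $p$, and identify $\stmod(kG)$ with $\Perf(k)^{tG}$. Let $\mathcal O^*(G)$ be the category of orbits $G/Q$ with $Q$ a nontrivial $p$-subgroup. We write $X(Q)$ for the value of a presheaf at $G/Q$.

\begin{Def}
A presheaf of finite sets $X$ on $\mathcal O^*(G)$ is a \emph{Smith presheaf} if $X(Q)\to X(K)^Q$ is bijective whenever $1\ne K\lhd Q$. For $A\in\Sep(\stmod(kG))$ we define a presheaf of sets by
\[
X_A(Q)=\Hom(A,k^{G/Q})=\Hom(\res^G_QA,k).
\]
\end{Def}

Since $\pi_0k^{tQ}=k$, Lemma~\ref{lem:tate} gives $X_{k^Y}(Q)=Y^Q$.

\begin{Lem}\label{lem:comb}
If $G$ is a $p$-group, then $Y\mapsto(Q\mapsto Y^Q)$ is an equivalence from finite $G$-sets without free orbits to Smith presheaves.
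\end{Lem}

\begin{proof}
Full faithfulness is the Yoneda lemma. Given $X$, consider the pairs $(K,x)$ with $x\in X(K)$, ordered by restriction. For such a pair let $M$ be the stabilizer of $x$ in $N_G(K)$, and let $\tilde x\in X(M)$ be the unique extension of $x$. If $(K,x)<(H,y)$, then $N=N_H(K)$ satisfies $K<N\le M$, and $y|_N=\tilde x|_N$.

Two things follow. First, $(K,x)$ is maximal exactly when $M=K$. Second, by descending induction on $|K|$, each pair lies below a unique maximal pair: any maximal pair strictly above $(K,x)$ lies above some $(N,\tilde x|_N)$, so it is the one above $(M,\tilde x)$.

Let $Y$ be the $G$-set of maximal pairs. The stabilizer of $(H,y)\in Y$ is $H$. So restriction defines natural maps $Y^K\to X(K)$, and we have just shown that they are bijective.
\end{proof}

Now let $E$ be elementary abelian of rank $r\ge1$. Let $\Lambda=k[x_1,\dots,x_r]\subseteq H^*(E,k)$ be the polynomial subring on a basis of $H^1(E,\F_2)$ if $p=2$, and on the Bocksteins of a basis of $H^1(E,\F_p)$ if $p$ is odd. For a commutative algebra $A$ in $\stmod(kE)$, the mapping spectrum $\Gamma A=\mathrm{map}(k,A)$ is an $\mathbb E_\infty$-algebra over $k^{hE}$. Put $I_A=\ker(\Lambda\to\pi_*\Gamma A)$. As $A$ is an algebra, $I_A$ is the annihilator of $\mathrm{id}_A$. So for $A\ne0$ its zero locus $V_A\subseteq E\otimes\bar k=\bar k^r$ is the support variety of $A$. We use the following facts.
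\begin{itemize}
\item[(i)] If $A\ne0$, then $V_A\ne\{0\}$. If $C\le E$ has order $p$ and $C\otimes\bar k\subseteq V_A$, then $\res^E_CA\ne0$. See \cite[Chapter 5]{Ben}.
\item[(ii)] For any finite group, an object of $\stmod(kG)$ with full support generates it as a thick tensor ideal \cite{BCR,BIK}.
\item[(iii)] If $A$ is a commutative algebra in $\stmod(kE)$ and $A\otimes D\simeq D^{\times d}$ as $D$-algebras for some descendable $D$, then $A\simeq k^{\times d}$. This is the triviality of the Galois group \cite[Theorem 9.9]{Mat}.
\end{itemize}

The proof of the next lemma is Serre's argument on ideals stable under Steenrod operations \cite{Ser}.

\begin{Lem}\label{lem:steenrod}
If $A\in\Sep(\stmod(kE))$ is nonzero, then $\res^E_CA\ne0$ for some $C\le E$ of order $p$.
\end{Lem}

\begin{proof}
The homotopy groups of $\mathbb E_\infty$-$\F_p$-algebras carry natural additive operations $P^i$ (read $Sq^i$ if $p=2$). They satisfy the Cartan formula and extend the Steenrod operations on the cohomology of spaces \cite{May}. By Theorem~\ref{thm:ramzi}, $A$ is an $\mathbb E_\infty$-algebra, so the kernel of $\pi_*k^{hE}\to\pi_*\Gamma A$ is stable under them. The operation $\sum_i(-1)^iP^i$ is the ring endomorphism of $\Lambda$ with $\lambda\mapsto\lambda^p$ for $\lambda\in k$ and $x_j\mapsto x_j-x_j^p$. It therefore preserves $I_A$.

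For $v\in\bar k^r$, let $v^{1/p}$ be the coordinatewise $p$-th root. The image of $f\in\Lambda$ under this endomorphism takes the value $f(v^{1/p}-v)^p$ at $v$. Hence $v\in V_A$ implies $v^{1/p}-v\in V_A$. Choose $0\ne v\in V_A$ with as few nonzero coordinates as possible, scaled so that one coordinate is $1$. Then $v^{1/p}-v$ has fewer nonzero coordinates, so it vanishes. Thus $v\in\F_p^r$, and (i) applies to the subgroup generated by $v$.
\end{proof}

\begin{Lem}\label{lem:full}
Let $A\in\Sep(\stmod(kE))$, and let $C\le E$ have order $p$. If $X_A(C)$ has an $E$-fixed point, then $A$ is descendable.
\end{Lem}

\begin{proof}
The fixed point is an $E/C$-invariant map $A\to k^{E/C}$. The invariance is coherent, because mapping spaces are discrete. We obtain ring maps
\[
k^{hE}\longrightarrow\Gamma A\longrightarrow(k^{tC})^{hE/C},
\]
whose composite is induced by $k^{hC}\to k^{tC}$. Since $C$ is a direct factor of $E$, the group $E/C$ acts trivially on this last map, which is a split injection of $k$-modules. So the composite is injective on homotopy groups. Hence $I_A=0$, and (ii) applies.
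\end{proof}

\begin{Prop}\label{prop:elab}
Every $A\in\Sep(\stmod(kE))$ is standard.
\end{Prop}

\begin{proof}
We induct on $r$, the case $r=1$ being \cite{BC}. In particular $\res^E_CA\simeq k^{X_A(C)}$ for each $C$ of order $p$. As $\pi_0A$ is finite dimensional, we may assume that $A$ is indecomposable. There are two cases.

\emph{Case 1: some $x\in X_A(C)$ has stabilizer $U\ne E$.} By induction $\res^E_UA$ is standard, so $X_A(U)=X_A(C)^U$. Thus $x$ extends to a map $f\colon A\to B:=k^{E/U}$, and the translates $gf$ for $g\in E/U$ are distinct. The algebra $B\otimes_AB$ is obtained from $B\otimes B=\prod_{g\in E/U}B$ by inverting the idempotent with components $(f,gf)(\delta)$. Since $B$ is indecomposable, Lemma~\ref{lem:graph}(b) shows that these components vanish for $g\ne1$. So $B\otimes_AB\simeq B$. By Lemma~\ref{lem:graph}(c), $B$ is a factor of $A$, and hence $A\simeq B$.

\emph{Case 2: $E$ acts trivially on $X_A(C)$ for every $C$ of order $p$.} Let $d$ be the largest cardinality of these sets. We use the splitting tower of \cite{Bal14}. Let $A_n$ be obtained from $A^{\otimes n}$ by inverting $\prod_{i<j}(1-\delta_{ij})$, where $\delta_{ij}$ is $\delta$ placed in the factors $i$ and $j$. Then
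\[
A\otimes A_n\simeq A_n^{\times n}\times A_{n+1}
\]
as $A_n$-algebras, and $X_{A_n}(C)$ is the set of $n$-tuples of distinct elements of $X_A(C)$. Thus $A_{d+1}$ restricts to zero on every $C$, and $A_{d+1}=0$ by Lemma~\ref{lem:steenrod}. Some $X_{A_d}(C)$ is nonempty with trivial action, so $A_d$ is descendable by Lemma~\ref{lem:full}. Since $A\otimes A_d\simeq A_d^{\times d}$, fact (iii) gives $A\simeq k^{\times d}$.
\end{proof}

\begin{Thm}\label{thm:stmod}
Let $G$ be a finite group.
\begin{itemize}
\item[(a)] If $G$ is a $p$-group, then $Y\mapsto k^Y$ is an equivalence from finite $G$-sets without free orbits to $\Sep(\stmod(kG))\op$.
\item[(b)] In general, $A\mapsto X_A$ is an equivalence from $\Sep(\stmod(kG))\op$ to the category of Smith presheaves on $\mathcal O^*(G)$.
\end{itemize}
\end{Thm}

\begin{proof}
In (a), full faithfulness is Lemma~\ref{lem:tate}. For essential surjectivity we induct on $|G|$. By Proposition~\ref{prop:elab} we may assume that the Frattini subgroup $F$ is nontrivial. Let $Y=\coprod_MG/M$, where $M$ runs over the maximal subgroups. Every elementary abelian subgroup is proper, so $k^Y$ has full support by Quillen stratification \cite[Chapter 5]{Ben}. It is descendable by (ii).

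Let $A$ be separable. By induction, $X_A$ is finite and satisfies the Smith condition on proper subgroups. So if all isotropy groups of a finite $G$-set $Z$ are proper and contain $F$, then $\Hom(A,k^Z)=\Map_G(Z,X_A(F))$, naturally in $Z$. This applies to $Y$ and $Y\times Y$, and \eqref{eq:descent} gives $X_A(G)=X_A(F)^G$. For a proper nontrivial $K\lhd G$ the subgroup $KF$ is proper, so
\[
X_A(K)^G=X_A(KF)^G=X_A(F)^G=X_A(G).
\]
Hence $X_A$ is a Smith presheaf. By Lemma~\ref{lem:comb} it is represented by a $G$-set $Z$ without free orbits. The representing element is a map $A\to k^Z$ inducing an isomorphism $X_{k^Z}\cong X_A$. On each proper subgroup both algebras are standard, so the map restricts to an equivalence. As $k^Y$ is descendable, the map is an equivalence. This proves (a).

By (a) and Lemma~\ref{lem:comb}, part (b) holds for $p$-groups. In general, $\stmod(kG)$ is the limit of the categories $\stmod(kQ)$ over $\mathcal O^*(G)\op$; see \cite[Section 9]{Mat} or \cite{GP}, and pass to dualizable objects. The functor $\Sep$ preserves this limit. Likewise, presheaves on $\mathcal O^*(G)$ form the limit of the categories of presheaves on the slices $\mathcal O^*(G)_{/(G/Q)}\simeq\mathcal O^*(Q)$, and the Smith condition is checked on slices. The functor $A\mapsto X_A$ commutes with restriction, so (b) follows.
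\end{proof}

Part (a) does not extend to all finite groups. Our example is modelled on the failure of the signalizer functor theorem in rank two.

\begin{Exa}\label{ex:counter}
Choose a prime $q\equiv1\pmod p$. Let $N$ be the group of upper unitriangular $3\times3$ matrices over $\F_q$, with elementary generators $a$, $b$ and $c=[a,b]$. Let $E=C_p\times C_p$ and choose independent characters $\chi_1,\chi_2\colon E\to\F_q^\times$. Let $E$ act on $N$ by scaling the entries corresponding to $a,b,c$ by $\chi_1,\chi_2,\chi_1\chi_2$, and put $G=N\rtimes E$. The kernels $U_1,U_2,U_3$ of these three characters are distinct and pairwise non-conjugate. Their centralizers in $N$ are $\langle a\rangle$, $\langle b\rangle$ and $\langle c\rangle$, and $N_G(E)=E$.

Let $X$ be the quotient of the presheaf $Q\mapsto(G/E)^Q$ obtained by collapsing to a point all values except those at the conjugates of $U_3$. This is well defined, since $(G/E)^E$ is already a point. For the same reason, $X$ is a Smith presheaf. Note that $\langle c\rangle$ acts freely on $X(U_3)\cong\langle c\rangle$.

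Suppose that $X(Q)\cong Y^Q$ naturally, for a $G$-set $Y$. Then $Y^E=Y^{U_1}=Y^{U_2}$ is a single point $y$. As $a$ centralizes $U_1$ and $b$ centralizes $U_2$, both fix $y$. So $c$ fixes $y\in Y^{U_3}$, a contradiction. By Theorem~\ref{thm:stmod}(b), $X$ corresponds to a separable commutative algebra in $\stmod(kG)$ which is not standard. For $p=2$ and $q=3$ the group $G$ has order $108$.
\end{Exa}

\begin{thebibliography}{NPR26}
\bibitem[Bal11]{Bal11} P. Balmer, \emph{Separability and triangulated categories}, Adv. Math. 226 (2011), 4352--4372.
\bibitem[Bal14]{Bal14} P. Balmer, \emph{Splitting tower and degree of tt-rings}, Algebra Number Theory 8 (2014), 767--779.
\bibitem[Bal15]{Bal15} P. Balmer, \emph{Stacks of group representations}, J. Eur. Math. Soc. 17 (2015), 189--228.
\bibitem[BC18]{BC} P. Balmer and J. F. Carlson, \emph{Separable commutative rings in the stable module category of cyclic groups}, Algebr. Represent. Theory 21 (2018), 399--417.
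\bibitem[Ben91]{Ben} D. J. Benson, \emph{Representations and cohomology II}, Cambridge University Press, 1991.
\bibitem[BCR97]{BCR} D. J. Benson, J. F. Carlson and J. Rickard, \emph{Thick subcategories of the stable module category}, Fund. Math. 153 (1997), 59--80.
\bibitem[BIK11]{BIK} D. J. Benson, S. B. Iyengar and H. Krause, \emph{Stratifying modular representations of finite groups}, Ann. of Math. 174 (2011), 1643--1684.
\bibitem[Bou]{Bou} N. Bourbaki, \emph{Commutative algebra, Chapters 1--7}, Springer, 1989.
\bibitem[Dre69]{Dre} A. Dress, \emph{A characterisation of solvable groups}, Math. Z. 110 (1969), 213--217.
\bibitem[GP26]{GP} J. O. G\'omez and L. Pol, \emph{Descent and finite permutation resolutions for discrete groups}, arXiv:2605.31384.
\bibitem[Mat16]{Mat} A. Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016), 403--541.
\bibitem[May70]{May} J. P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970, 153--231.
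\bibitem[NP24]{NP} N. Naumann and L. Pol, \emph{Separable commutative algebras and Galois theory in stable homotopy theories}, Adv. Math. 449 (2024), 109736.
\bibitem[NPR24]{NPR} N. Naumann, L. Pol and M. Ramzi, \emph{Separable commutative algebras in equivariant homotopy theory}, arXiv:2411.06845.
\bibitem[NPR26]{NPRGal} N. Naumann, L. Pol and M. Ramzi, \emph{The Galois theory of $G$-spectra and the Burnside ring}, arXiv:2605.10280.
\bibitem[Ram23]{Ram} M. Ramzi, \emph{Separability in homotopical algebra}, arXiv:2305.17236.
\bibitem[Ser65]{Ser} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology 3 (1965), 413--420.
\bibitem[Sta]{Stacks} \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.
\bibitem[Th\'e88]{The} J. Th\'evenaz, \emph{Some remarks on $G$-functors and the Brauer morphism}, J. Reine Angew. Math. 384 (1988), 24--56.
\bibitem[Wis25]{Wis} N. Wisdom, \emph{Affine \'etale group schemes over Tambara fields}, arXiv:2508.09365.
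\end{thebibliography}

\end{document}
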